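\documentclass[letterpaper,11pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}
\usepackage{hyperref}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\price}{\operatorname{price}}
\newcommand{\cB}{\mathcal{B}}

\begin{document}
\title{A sharp threshold for spanning spheres in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Luria and Tessler found the sharp threshold at which a random $2$-complex acquires a spanning $2$-sphere. In higher dimensions even the exponent of the threshold was unknown, for lack of good bounds on the number of triangulated spheres.

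We show that for every $d\ge3$ the Linial--Meshulam complex acquires a spanning $d$-sphere at the sharp threshold $p=\left(\frac{e}{\gamma n}\right)^{1/d}$, where $\gamma=(d+1)^{d+1}/d^d$. The main ingredient is a new upper bound on the number of $d$-spheres with given numbers of vertices and facets.
\end{abstract}

\maketitle

\section{Introduction}
By P\'osa's theorem \cite{Posa}, the random graph $G(n,p)$ becomes Hamiltonian when $p$ is of order $\frac{\log n}{n}$. Luria and Tessler \cite{LT} proposed a topological version of this problem, in which the circle is replaced by a sphere.

\begin{dfn}
Let $X$ be a $d$-dimensional simplicial complex. A subcomplex that contains every vertex of $X$ and triangulates $S^d$ is called a \emph{Hamiltonian $d$-sphere}.
\end{dfn}

The Linial--Meshulam complex $X_d(n,p)$ has vertex set $[n]$ and a complete $(d-1)$-skeleton, and its $d$-faces are chosen independently with probability $p$. The main theorem of \cite{LT} is that for $d=2$ Hamiltonian spheres have a sharp threshold at $p=\sqrt{27e/(256n)}$. Its proof rests on Tutte's enumeration of planar triangulations.

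No such enumeration is available for $d\ge3$. The number $N$ of facets is no longer determined by $n$, and Gromov's question of whether there are only exponentially many spheres with $N$ facets is still open (see \cite{CP,DP}). Applied to a stacked sphere of bounded degree, a theorem of Parczyk and Person \cite{PP} gives a Hamiltonian sphere when $p=\omega(n^{-1/d})$. A matching first moment argument requires a bound of the form $2^{O(N)}n^{N/d}$ on the number of labeled spheres. Georgakopoulos, Haslegrave and Larsson Danielsson \cite{GHL} met this obstacle in the weighted version of the problem. The bounds available to them were $2^{O(N)}N^{\beta N}$ with $\beta=8/21$ for $d=3$ and $\beta=1$ for $d=4$, and they obtained the right exponent for all spheres only by assuming a positive answer to Gromov's question.

We determine the sharp threshold in all the remaining dimensions, unconditionally. Throughout,
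\[
d\ge3,\qquad \gamma=\frac{(d+1)^{d+1}}{d^d},\qquad h=(d+2)(d-1).
\]

\begin{theorem}\label{thm:main}
Fix $d\ge3$ and $\varepsilon>0$, and let $X\sim X_d(n,p)$.
\begin{enumerate}
\item\label{it:below} For $p<(1-\varepsilon)\left(\frac{e}{\gamma n}\right)^{1/d}$, with probability $1-o(1)$ there is no Hamiltonian $d$-sphere in $X$.
\item\label{it:above} For $p>(1+\varepsilon)\left(\frac{e}{\gamma n}\right)^{1/d}$, with probability $1-o(1)$ there is a Hamiltonian $d$-sphere in $X$.
\end{enumerate}
\end{theorem}

The constant $\gamma$ is the growth rate of the \emph{stacked} spheres, those obtained from the boundary of a simplex by repeatedly subdividing a facet with a new vertex. It also appears in the work of Lubetzky and Peled \cite{LP}, who showed that a fixed simplex boundary acquires a stacked filling, not required to be spanning, at $p=(\gamma n)^{-1/d}$.

A stacked sphere has $dn-h$ facets, which is the least possible. We call $x=N-dn+h$ the \emph{excess} of a $d$-sphere with $n$ vertices and $N$ facets. Item \ref{it:below} comes from the following estimate.

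\begin{theorem}\label{thm:count}
For every $d\ge3$ there is $\alpha<1/d$ with the following property. For every $\delta>0$ there is $C_\delta$ such that the number of isomorphism classes of $d$-spheres with $n$ vertices and excess $x$ is at most
\[
C_\delta^{\,x+1}(\gamma+\delta)^n\,n^{\alpha x}.
\]
\end{theorem}

This also closes the gap between the exponents in \cite{GHL}.

\begin{cor}
There are at most $2^{O(N)}n^{N/d}$ triangulations of $S^d$ with vertex set $[n]$ and $N$ facets. If the $d$-faces on $[n]$ get independent uniform weights in $[0,1]$, then the lightest Hamiltonian $d$-sphere has weight $\Theta(n^{1-1/d})$ with probability $1-o(1)$.
\end{cor}

The first statement holds because $n!\,n^{x/d}\le n^{(N+h)/d}$ and $n,x\le N$. The second then follows from \cite[Theorem 1.2]{GHL}, by which a bound $2^{O(N)}N^{\beta N}$ with $\beta\le 1$ places the minimum weight between $\Omega(n^{1-\beta})$ and $O(n^{1-1/d})$.

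\subsection{The plan of the paper and the proof}
\subsubsection{The main ideas}
Near the threshold, each unit of excess lowers the probability that a given sphere appears by a factor of order $n^{1/d}$. We can therefore afford superexponentially many spheres, and we do not need to answer Gromov's question.

We first simplify a sphere by splitting connected sums and by bistellar flips. This represents it as a tree of blocks with a few additional identifications. Most blocks of a sphere of small excess are boundaries of simplices, and these produce the factor $\gamma^n$. The other blocks are called \emph{irreducible}. We count them by two methods, both of which use a random order of the vertices.

The first method assembles the sphere from separate simplices. A gluing is cheap if it belongs to a spanning tree or closes the cycle around a face of codimension two. This principle is due to Durhuus and J\'onsson \cite{DJ} and was developed in \cite{BZ,Ben}. Like Chapuy and Perarnau \cite{CP}, we combine it with the planarity of links in codimension three. Averaging over vertex orders, as in the work on tight triangulations \cite{BD2,BDSS,Murai}, then bounds the number of expensive gluings by a multiple of the excess. This suffices for $d=3,4$.

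The second method reveals the facets one by one and counts how often a vertex must be named. A facet with two known neighbors usually needs no name. In an irreducible sphere few facets have fewer than two earlier neighbors. A random order is used in a similar way to find small contagious sets in bootstrap percolation \cite{ABW,Reich}. This suffices for $d\ge7$. For $d=5,6$ we use the two methods together.

For Item \ref{it:above} we use the second moment method, as in \cite{LT}. We apply it to chains of stacked spheres of bounded size. Their growth rate is close to $\gamma$, and their bounded degrees make the overlaps easy to count.

\subsubsection{The structure of the proof}
Sections \ref{sec:planar} and \ref{sec:tri} collect facts on planar graphs and on spheres. Section \ref{sec:proof} opens with the first moment. Subsection \ref{step1} reduces Theorem \ref{thm:count} to irreducible spheres. The two counting methods are developed in Subsections \ref{step2} and \ref{step3} and applied in Subsection \ref{step4}. Subsection \ref{step5} contains the second moment. Two elementary lemmas are proved in the appendix.

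The letter $C$ denotes a constant that depends only on $d$ and may change from line to line. Further dependence is shown by a subscript.

\section{Planar Graphs}\label{sec:planar}
Let $L$ be a triangulation of $S^2$. Keep each vertex independently with probability $t$, and let $b_L(t)$ be the expected number of components of the graph induced on the kept vertices. The integral of the first bound below is the inequality of Burton, Datta, Singh and Spreer \cite{BDSS}; see also \cite{Murai}. We include a proof of the version we need.

\begin{lem}\label{lem:planar}
If $L$ has $m$ vertices and $s=1-t$, then
\[
b_L(t)\le 1-s^4+(m-4)ts^3 .
\]
If $L$ has no vertex of degree $3$, then $t^3s^{m-3}$ may be subtracted from the right hand side.
\end{lem}

\begin{proof}
For $m=4$ there is equality. For $m\ge5$, choose a vertex $u$ that lies on no separating triangle. (If separating triangles exist, take a side of one with the fewest interior vertices, and let $u$ be interior to it.) Let $uv$ be an edge, lying in the faces $uva$ and $uvb$. Then $a,b$ are the only common neighbors of $u$ and $v$, so contracting $uv$ gives a triangulation $L'$ with $m-1$ vertices.

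Expose the vertices other than $u,v$. Let $i_u$, $i_v$ and $i$ be the numbers of components adjacent to $u$, to $v$, and to both. Adding only $u$, only $v$, or both changes the number of components by $1-i_u$, $1-i_v$, or $1-i_u-i_v+i$, respectively. The last quantity is also the effect of adding the merged vertex in $L'$. Hence
\[
b_L(t)-b_{L'}(t)=ts\,\E[1-i]\le ts\big(\Pr(i=0)-\Pr(i\ge2)\big).
\]
If $i=0$ then neither $a$ nor $b$ is kept, so $\Pr(i=0)\le s^2$. The first bound follows by induction.

If $\deg u\ge4$ then $a$ and $b$ are not adjacent, since $uab$ would be a separating triangle. Keeping only $a$ and $b$ then gives $i=2$, so $\Pr(i\ge2)\ge t^2s^{m-4}$.
\end{proof}

\section{Triangulations}\label{sec:tri}
We need a class of complexes that is closed under taking links, and we prove Theorem \ref{thm:count} for this larger class. From now on a \emph{$d$-sphere} is a $d$-dimensional simplicial complex in which the link of every face $\sigma$, including the empty face, has the $\mathbb F_2$-homology of $S^{d-|\sigma|}$. Every triangulation of $S^d$ has this property, and in dimensions at most $2$ the converse holds.

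Faces of codimension one and two are \emph{ridges} and \emph{hinges}. Each ridge lies in two facets, which are \emph{neighbors}. The \emph{degree} of a hinge is the number of facets containing it. The facets containing any given face are connected under the neighbor relation. So a sphere is determined by the way its facets are attached along ridges, and it has at most $(d+1)!N$ automorphisms. A \emph{missing facet} is a non-face of size $d+1$ all of whose proper subsets are faces. It is standard, by Alexander duality, that a sphere with a missing facet is the connected sum of two spheres along it.

Write $f_i$ for the number of $i$-faces, so that $n=f_0$ and $N=f_d$, and put $g=f_1-(d+1)n+\binom{d+2}2$. We use the lower bound theorem of Barnette and Kalai; a proof for all normal pseudomanifolds is given in \cite{BD1}.

\begin{theorem}[\cite{Bar,Kalai,BD1}]\label{thm:LBT}
A sphere of dimension $d\ge3$ satisfies $g\ge0$ and $x\ge0$, and $x=0$ if and only if it is stacked.
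\end{theorem}

In particular $n\le N$. The Dehn--Sommerville relations \cite{Klee} give $N=f_1-n$ for $d=3$, and
\begin{equation}\label{eq:DS}
f_{d-3}=\begin{cases}5n-15+x/2,& d=4,\\ 15n-70+2g+x,& d=5,\\ 35n-210+5g+5x/2,& d=6.\end{cases}
\end{equation}
It follows that $N\le n^2$ for $d=3,4$.

Suppose that the link of a face $B$ is the boundary $\partial A$ of a simplex $A$ that is not a face. Replacing the $|A|$ facets of $\partial A*B$ by the $|B|$ facets of $A*\partial B$ gives another sphere. If $2\le|B|<|A|$ we call this a \emph{reducing flip}. It keeps the vertex set and lowers the excess.

\begin{dfn}
A sphere is \emph{irreducible} if it is not the boundary of a simplex, has no missing facet, and admits no reducing flip.
\end{dfn}

For a facet $F$ and $v\in F$, write the neighbor of $F$ across the ridge $F-v$ as $F-v+w_F(v)$. The fibers of $w_F$ partition $F$ into \emph{classes}. Their sizes $(a_1,\dots,a_q)$ form the \emph{type} of $F$.

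\begin{lem}\label{lem:types}
In an irreducible sphere no edge has the boundary of a simplex as its link. Moreover, the type of every facet satisfies
\begin{equation}\label{eq:types}
q\ge3\qquad\text{and}\qquad a_1,\dots,a_q\le d-2 .
\end{equation}
\end{lem}

\begin{proof}
Suppose that $\lk B=\partial A$ with $|B|\le2$. Then $B\neq\emptyset$. The set $A$ is a face, since otherwise we have a missing facet or a reducing flip. If $|B|=2$, then for each $b\in B$ all proper subsets of $A+b$ are faces, so $A+b$ is a facet. In both cases the sphere contains, and hence equals, $\partial(A\cup B)$. This is a contradiction.

If $A$ is a class of $F$ with value $w$, then $\lk(F\setminus A)$ contains $\partial(A+w)$, and so equals it. Hence $|F\setminus A|\ge3$. Finally, suppose that there are just two classes $A,B$, with values $w\neq w'$ and $|A|\ge|B|$. Since $\lk A=\partial(B+w')$ does not contain $w$, the set $A+w$ is not a face. Thus $B$ admits a reducing flip, again a contradiction.
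\end{proof}

We next formulate the principle of \cite{DJ,BZ} in a way that can be used twice. Consider disjoint spheres of the same dimension, called \emph{blocks}. A \emph{gluing} is a set of disjoint pairs of their facets, where each pair comes with a bijection between the two vertex sets. A \emph{flag} is a facet together with one of its ridges.

The \emph{walk} from a flag $(G,\rho)$ alternates two moves. It \emph{turns} to the other facet of the same block that contains $\rho$. If that facet is paired, it \emph{jumps} to the partner, transporting $\rho$ by the bijection; otherwise it stops. A new pair $\{G,H\}$ is \emph{forced} if the walk from some flag $(G,\rho)$ stops at $H$ and the bijection of the pair extends the transport of $\rho$.

\begin{lem}\label{lem:forced}
If the blocks have $Z$ flags in total, then a given gluing has at most $\binom Zu^2$ extensions by $u$ successively forced pairs.
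\end{lem}

\begin{proof}
In the extended gluing, turns and jumps form a graph of maximum degree two on the flags. Each forced pair closes its walk into a cycle of this graph. These cycles are distinct, hence disjoint, so the lengths of the walks sum to at most $Z$. Record the set of starting flags and the length of the walk from each. There are at most $\binom Zu^2$ records.

Suppose that two extensions have the same record, and go through the pairs of the first in order. The walk that forces the next pair uses only pairs already known to belong to both extensions. The walk with the same start and length in the second extension is therefore identical, and it forces the same pair.
\end{proof}

The last lemma of this section is proved in the appendix.

\begin{lem}\label{lem:sparse}
Let $F$ be a nonempty set of facets of a stacked $d$-sphere, covering $v$ vertices. Then $|F|\le dv-h$, and the inequality is strict unless $F$ consists of all the facets.
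\end{lem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
We first deduce Item \ref{it:below} from Theorem \ref{thm:count}. Choose $\delta$ with $(1+\delta/\gamma)(1-\varepsilon)^d<1$. The expected number of Hamiltonian spheres is at most
\[
\sum_{x\ge0}n!\,C_\delta^{x+1}(\gamma+\delta)^nn^{\alpha x}p^{dn-h+x}
\le n^{O(1)}\big((1+\delta/\gamma)(1-\varepsilon)^d\big)^n\sum_{x\ge0}(C_\delta n^\alpha p)^x .
\]
Since $\alpha<1/d$ we have $n^\alpha p\to0$, so this is $o(1)$.

The next four steps prove Theorem \ref{thm:count}, and the last one proves Item \ref{it:above}.

\subsection{Step one: Reduction to irreducible spheres}\label{step1}
We show that Theorem \ref{thm:count} in dimension $d$ follows from the next proposition in the same dimension.

\begin{prop}\label{prop:irr}
\begin{enumerate}
\item\label{it:size} Every irreducible $d$-sphere satisfies $N\le Cx$.
\item\label{it:number} There is $0<\alpha<1/d$ such that at most $C^Nn^{\alpha x}$ isomorphism classes of irreducible $d$-spheres have $n$ vertices and $N$ facets.
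\end{enumerate}
\end{prop}

Given a gluing of $d$-dimensional blocks, take the unpaired facets, and attach each of them along each of its ridges to the facet at which the corresponding walk stops. If the result is $M$, we say that the gluing \emph{presents} $M$.

\begin{lem}\label{lem:present}
Every sphere $M$ with $n$ vertices and excess $x$ is presented by a gluing with the following properties.
\begin{itemize}
\item At most $n-d-1+x$ blocks are boundaries of simplices. The others are irreducible, have at most $n$ vertices each, and have total excess at most $x$.
\item The pairs consist of a spanning tree on the blocks, followed by at most $dx$ successively forced pairs.
\end{itemize}
\end{lem}

\begin{proof}
We use induction on $N$. If $M$ is irreducible or the boundary of a simplex, one block suffices. If $M$ is a connected sum, join presentations of the two summands by one new tree pair. The bounds persist because $n-d-1$ and $x$ are additive under connected sums.

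Otherwise a reducing flip replaces $\partial A*B$ by $A*\partial B$ and gives a sphere $M'$ of excess at most $x-1$. Add the block $\partial(A\cup B)$ to a presentation of $M'$. For each $b\in B$, pair its facet $G_b=(A\cup B)-b$ with the same facet of $M'$. This presents $M$. Put the pair of one element $b_0$ into the tree. For $b\ne b_0$, the walk from the flag $(G_b,G_b-b_0)$ of the new block turns to $G_{b_0}$, jumps to the facet $G_{b_0}$ of $M'$, and stops at its neighbor $G_b$ in $M'$. So the remaining $|B|-1\le d$ pairs are forced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:count}, assuming Proposition \ref{prop:irr}]
We count the presentations in Lemma \ref{lem:present}, taking $\delta$ small. Order the vertices of some unpaired facet, and explore the tree depth first from there. Every block is entered through an ordered facet. For each isomorphism class of a block with an ordered facet, fix in advance an order of the other facets and of their vertices.

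The tree of blocks is then determined by a list and a word. The list contains the irreducible blocks with their entry facets, in the order of the exploration. The word has one letter for the root and one for each non-entry facet. The letter is $0$, $1$ or $2$ according as the tree attaches nothing, the boundary of a simplex, or an irreducible block there.

By Proposition \ref{prop:irr}, an irreducible block has excess $x'\ge1$, and for each $x'$ there are at most $C^{x'}n^{\alpha x'}$ choices for the block and its entry facet. So there are at most $C^xn^{\alpha x}$ lists.

The irreducible blocks have at most $Cx$ facets in total. Hence the word has $m\le n+x$ ones, at most $x$ twos, and at most $dm+Cx+1$ zeros. Give the letters $0,1,2$ the weights $\frac{(1-\delta)d}{d+1}$, $\frac{1-\delta}{d+1}$, $\delta$. The words of any fixed length have total weight $1$. Our words have length at most $C(n+x)$ and weight at least $\gamma^{-n}(1-\delta)^{(d+1)n}C_\delta^{-x-1}$. So there are at most $C_\delta^{x+1}(\gamma+C\delta)^n$ of them.

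Finally, there are $Z\le C(n+x)$ flags. By Lemma \ref{lem:forced}, the forced pairs can be added in at most
\[
\sum_{u\le dx}\binom Zu^2\le\big(\delta^{-dx}(1+\delta)^Z\big)^2
\]
ways. Multiplying the three bounds and rescaling $\delta$ proves the theorem.
\end{proof}

\subsection{Step two: Counting by gluing simplices}\label{step2}
For a $d$-sphere $M$ put
\[
\bar c(M)=1+\frac{d-2}{2(d+2)}\,N-\frac d2\binom{d+2}4^{-1}f_{d-3}.
\]
Substituting $N=dn-h+x$ and \eqref{eq:DS}, we get
\begin{equation}\label{eq:cbar}
\bar c=\frac x{10}\quad(d=3,4),\qquad \bar c=\frac{x-g}7\quad(d=5),\qquad \bar c=\frac x7-\frac{3g}{14}\quad(d=6).
\end{equation}

\begin{lem}\label{lem:glue}
At most $C^NN^y$ isomorphism classes of $d$-spheres have $N$ facets and $\bar c\le y$.
\end{lem}

\begin{proof}
View $M$ as a gluing of $N$ blocks, namely the boundaries of its facets, with one pair for each ridge of $M$. A ridge is forced if it is the last unglued ridge around some hinge.

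Give the vertices independent uniform times in $[0,1]$. Write each face $\tau$ of size $d-2$ in increasing order of time, and process these faces lexicographically. When processing $\tau$ we glue all the remaining ridges that contain it, as follows.

The link $L=\lk\tau$ is a triangulation of $S^2$. Let $U$ be the set of its vertices that precede the last vertex of $\tau$, and let $b_\tau$ be the number of components of the graph induced on $U$. The ridge $\tau+u+v$ is already glued exactly when the edge $uv$ meets $U$. Let $I_\tau$ be the number of triangles of $L$ that miss $U$. The glued ridges divide the dual graph of $L$ into $I_\tau+b_\tau$ components. Choose $I_\tau+b_\tau-1$ ridges that connect these components, and glue them. By planar duality, the edges of $L$ that are still unglued form a forest. Removing its leaves one at a time shows that the remaining ridges are successively forced.

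Each facet is counted by $I_\tau$ only when $\tau$ consists of its first $d-2$ vertices, so $\sum_\tau I_\tau=N$. A forced ridge joins facets that are already connected. The chosen ridges therefore consist of a spanning tree on the facets and
\begin{equation}\label{eq:c}
c=1+\sum_\tau(b_\tau-1)\ge0
\end{equation}
further ridges.

The last time in $\tau$ has density $(d-2)t^{d-3}$. If $\lk\tau$ has $m_\tau$ vertices, integrating Lemma \ref{lem:planar} gives
\[
\E[b_\tau-1]\le\binom{d+2}4^{-1}\Big(\frac{d-2}4(m_\tau-4)-1\Big).
\]
Counting triangles in the links gives $\sum_\tau(2m_\tau-4)=\binom{d+1}3N$. Summing over $\tau$, we obtain $\E c\le\bar c(M)$. So some order has $c\le y$.

Up to isomorphism there are at most $C^N$ ways to glue $N$ simplices along a tree. The $c$ further pairs can be chosen in at most $(CN^2)^c/c!\le e^{CN}N^c$ ways, and $c\le CN$. By Lemma \ref{lem:forced}, the forced pairs can be added in at most $C^N$ ways.
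\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:irr}\ref{it:size}]
It is enough to show that $n\le Cx$. Let $m_v$, $N_v$ and $x_v$ be the number of vertices, the number of facets and the excess of $\lk v$.

Let $d\ge4$. By Lemma \ref{lem:types} no vertex link is stacked, so $x_v\ge1$ by Theorem \ref{thm:LBT}. Using $\sum N_v=(d+1)N$ and $\sum m_v=2f_1$, we get
\[
n\le\sum_vx_v=(d+1)x-2(d-1)g\le(d+1)x .
\]

Let $d=3$. By Lemma \ref{lem:types} the stronger bound in Lemma \ref{lem:planar} applies to every vertex link. Together with \eqref{eq:c} this gives
\[
0\le\E c\le\frac x{10}-\sum_v\int_0^1t^3(1-t)^{m_v-3}\,dt .
\]
We may assume that $x\le n$. Then $\sum m_v=2(N+n)<10n$, so at least half of the vertices have $m_v\le20$. Hence the sum of the integrals is at least $n/C$.
\end{proof}

\subsection{Step three: Counting by naming vertices}\label{step3}
In this step spheres have vertex set $[n]$. Fix an integer $K\ge3$ and a cutoff $t_0\in[0,1)$. A positive cutoff will be used only for $d=5,6$, and in that case we assume the following bound.

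\begin{itemize}
\item[$(*)$] At most $C^{N'}n^{m+x'/5}$ spheres of dimension $d-1$ with vertices in $[n]$ have $m$ vertices, $N'$ facets and excess $x'$.
\end{itemize}

A hinge is \emph{heavy} if its degree exceeds $K$. There are at most $CN/K$ heavy hinges. For a facet $F$, let $\theta(F)\in[0,1]$ be the maximum of $\log_n\deg\eta$ over the heavy hinges $\eta\subset F$, and let $\theta(F)=0$ if there are none.

Give the vertices distinct times $t(v)\in[0,1]$. A vertex is \emph{early} if $t(v)<t_0$, and a facet is \emph{late} if it has no early vertex. Put
\[
R(F)=\{v\in F:\ t(w_F(v))<t(v)\}.
\]
The \emph{price} of an early vertex $v$ is $m_v+x_v/5+1$. The price of a late facet is
\[
\price(F)=\begin{cases}
2-\theta(F),& R(F)=\emptyset,\\
1,& |R(F)|=1,\\
\theta(F),& |R(F)|\ge2\text{ and $F-u-v$ is heavy for all distinct }u,v\in R(F),\\
0,&\text{otherwise.}
\end{cases}
\]
All other vertices and facets have price $0$.

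\begin{lem}\label{lem:code}
At most $C_K^Nn^{y+CN/K}$ spheres on $[n]$ with $N$ facets have total price at most $y$ for some choice of times.
\end{lem}

\begin{proof}
We may assume that $N>K$. Call $\log_2n$ bits a \emph{name}. We encode the sphere with $y+CN/K$ names and $C_KN$ further bits. The code consists of a header and a sequence of instructions.

\emph{The header.} We write down the early vertices and their links. By $(*)$, their prices pay for the names. We also list the heavy hinges and their degrees, using $CN/K$ names.

Next, assign each late facet with $R(F)=\emptyset$ and $\theta(F)>0$ to a hinge that attains $\theta(F)$. If $m$ facets are assigned to a hinge of degree $D$, we write down $m$ and an unordered set of $m$ pairs of vertices. There are at most
\[
n^{2m}/m!\le(n^2/D)^me^D
\]
such sets. The degrees sum to at most $CN$, so this takes $2-\theta(F)$ names for each such facet and $CN$ bits in total. All the facets given so far are declared \emph{described}.

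\emph{The instructions.} Order the facets by putting the late ones last, in increasing order of $\sum_{v\in F}t(v)$. The neighbors that precede a late facet $F$ are exactly those across $F-v$ with $v\in R(F)$. Call them its \emph{lower} neighbors.

We process the facets not yet described in this order. A processed facet is either described or waiting. The waiting facets are partitioned into \emph{clusters} $\cB$ of at most $K$ facets, whose vertex sets satisfy
\begin{equation}\label{eq:cluster}
|V(\cB)|\le d-1+\price(\cB).
\end{equation}
Let $F$ be the next facet, let $\cB_1,\dots,\cB_j$ be the clusters that contain lower neighbors of $F$, and let $\cB=\{F\}\cup\cB_1\cup\dots\cup\cB_j$. Note that any two neighbors of $F$ share at least $d-1$ vertices, and that their union contains $F$. There are three cases.

\begin{enumerate}[label=(\roman*)]
\item \emph{No lower neighbor is described.} Then $\cB$ satisfies \eqref{eq:cluster}. Indeed, if $R(F)=\emptyset$ then $F$ has $d+1$ vertices and price $2$. If $|R(F)|=1$ then $F$ adds at most one vertex and has price $1$. If $|R(F)|\ge2$ then $F$ adds no vertex, and each $\cB_i$ shares at least $d-1$ vertices with $\cB_1$.

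If $|\cB|\le K$, it becomes a cluster. Otherwise we describe it in the header by its isomorphism class and the names of its vertices. This takes $C_K$ bits and at most $\price(\cB)+d-1$ names, and it happens at most $N/K$ times.

\item \emph{A lower neighbor $F'$ is described, and either $j\ge1$ or $|R(F)|=1$.} Then $\cB$ has at most $\price(\cB)$ vertices outside $F'$. This is clear if $|R(F)|=1$. If $j\ge1$, it follows from \eqref{eq:cluster}, since each $\cB_i$ shares at least $d-1$ vertices with $F'$ and $F\subset F'\cup V(\cB_1)$. We describe $\cB$ by an instruction attached to $F'$. It gives the isomorphism class of $\cB$ relative to $F'$, in $C_K$ bits, and the names of the vertices outside $F'$.

\item \emph{All lower neighbors are described, and $|R(F)|\ge2$.} Choose distinct $u,v\in R(F)$, if possible so that $\eta=F-u-v$ is not heavy. Let $F',F''$ be the corresponding neighbors. We describe $F$ by an instruction attached to $F'$. It gives the position of $\eta$ in $F'$, an index $i\le\deg\eta$ that identifies $F''$ as explained below, and the position of $F$ in $F'\cup F''$. Since $\sum i^{-1-1/K}<\infty$, a prefix code writes $i$ in $(1+1/K)\log_2i+C_K$ bits. So the instruction takes at most $\price(F)+1/K$ names and $C_K$ bits.
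\end{enumerate}

A cluster that survived to the end would contain every neighbor of each of its members, and hence all $N>K$ facets. So every facet is eventually described, and each price is spent at most once.

\emph{Decoding.} The decoder keeps a list of facets, starting with those of the header in lexicographic order. Whenever a facet enters the list, the decoder reads the instructions attached to it, of which there are at most $d+1$. It repeatedly takes the first unexecuted instruction that is \emph{ready} among those it has read, and appends the resulting facets in lexicographic order. An instruction from case (ii) is always ready. One from case (iii) is ready when the list has at least $i$ facets containing $\eta$, and $F''$ is then the $i$-th of them.

To define the indices and the order of the instructions in the code, the encoder runs the same procedure, regarding an instruction from case (iii) as ready once $F''$ is in the list. It then sets $i$ to be the rank of $F''$ among the listed facets that contain $\eta$. With this choice the two runs coincide. Every instruction refers only to facets described before it was created, so by induction all instructions are executed.
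\end{proof}

Now take the times to be independent and uniform. Put $s=1-t_0$ and $\mu=\frac{1+t_0}{1-t_0}$. For a type $a=(a_1,\dots,a_q)$, let $\mu_j=\mu$ if $a_j=1$ and $\mu_j=1$ otherwise. Give each vertex of the $j$-th class the weight $\omega=\mu_j/a_j$. Let $\kappa$ be the maximum of $\sum\omega(u)\omega(v)$ over all families of disjoint pairs $\{u,v\}$, and define
\[
\Lambda(a,t_0)=\frac{s^{d+1+q}}{\Pi}\,\Sigma,\qquad\text{where}\quad \Pi=\prod_j(a_j+1),\quad \Sigma=1+\sum_j\mu_j+\max(1,\kappa).
\]

\begin{lem}\label{lem:price}
The expected total price of the facets is at most $\sum_F\Lambda(a(F),t_0)+CN/K$, where $a(F)$ is the type of $F$.
\end{lem}

\begin{proof}
Call $\{u,v\}\subset F$ a \emph{heavy pair} if $F-u-v$ is heavy. Suppose that $F$ has two heavy pairs $\{u,v\}$ and $\{u,v'\}$. Then in the planar link of $F-u-v-v'$, the triangle $uvv'$ has two vertices of degree greater than $K$. A link with $k$ such vertices has at most $3k$ edges between them, and so at most $6k$ such triangles. Each heavy hinge gives such a vertex in $d-1$ links. So there are at most $CN/K$ facets of this kind, and each has price at most $2$.

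Now let $F$ have disjoint heavy pairs. The classes of $F$, each taken together with its value $w$, are disjoint sets, so they behave independently. The $j$-th class has no early vertex and misses $R(F)$ with probability $s^{a_j+1}/(a_j+1)$, since $w$ must come last. It has no early vertex and meets $R(F)$ exactly once with $\mu_j$ times this probability. Indeed, $w$ must then come second to last. For $a_j\ge2$ this forces $t(w)\ge t_0$, and for $a_j=1$ the probability is $(1-t_0^2)/2$. By symmetry, the vertex that lies in $R(F)$ is uniform in the class.

The third case in the definition of the price occurs only if $R(F)$ is itself a heavy pair. The two vertices of a heavy pair lie in different classes, since otherwise the hinge has degree $3$. Therefore
\[
\E\price(F)\le\frac{s^{d+1+q}}\Pi\Big(2-\theta(F)+\sum_j\mu_j+\kappa\,\theta(F)\Big)\le\Lambda(a(F),t_0).\qedhere
\]
\end{proof}

\subsection{Step four: Analysis for irreducible spheres}\label{step4}
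The following numerical facts are checked in the appendix.

\begin{lem}\label{lem:numbers}
Let $\Lambda(t_0)$ be the maximum of $\Lambda(a,t_0)$ over the partitions $a$ of $d+1$ that satisfy \eqref{eq:types}.
\begin{enumerate}
\item If $d\ge7$, then $\Lambda(0)<1/d$.
\item If $d=6$, then $\Lambda(t_0)+\frac75t_0<\frac16$ for some $t_0>0$.
\item If $d=5$, then $\Lambda(0.04)<0.1467$.
\end{enumerate}
\end{lem}

\begin{proof}[Proof of Proposition \ref{prop:irr}\ref{it:number}]
We may assume that $n$ is large. We first observe that the required bound holds for any class of spheres, closed under relabeling, whose expected total price is at most $(\lambda+C/K)N$ for every $K$, with a fixed $\lambda<1/d$. Indeed, for a large constant $K$, Lemma \ref{lem:code} bounds the number of labeled spheres in the class by $C^Nn^{\alpha N}$ with $\alpha<1/d$. Each isomorphism class has at least $n!/((d+1)!N)$ labelings. So there are at most $C^Nn^{\alpha N-n}$ classes, and $\alpha N-n\le\alpha(N-dn)\le\alpha x$.

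\emph{The case $d\ge7$.} Take $t_0=0$. By Lemmas \ref{lem:types}, \ref{lem:price} and \ref{lem:numbers}, the observation applies.

\emph{The cases $d=3,4$.} Here $N\le n^2$, so Lemma \ref{lem:glue} and \eqref{eq:cbar} give the bound $C^Nn^{x/5}$. This holds for all spheres, irreducible or not. In particular, $(*)$ holds for $d=5$.

For $d=5,6$ and $N\le n^{1.1}$, the same lemma gives $C^Nn^{1.1x/7}$, and $1.1/7<1/6$. So in the remaining cases we assume that $N>n^{1.1}$, and hence $n=o(N)$.

\emph{The case $d=5$.} First consider the spheres with $f_1>0.31N$. They have $N<2n^2$ and $g\ge0.309N\ge0.309x$. By Lemma \ref{lem:glue} and \eqref{eq:cbar}, their number is at most
\[
C^N(2n^2)^{0.691x/7}\le (2C)^Nn^{0.198x}.
\]
For the spheres with $f_1\le0.31N$, take $t_0=0.04$. Since $x_v=N_v-4m_v+18$, the expected total price of the vertices is
\[
t_0\,\frac{6N+2f_1+23n}5\le(0.05296+o(1))N.
\]
As $0.1467+0.05296<1/5$, the observation applies.

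\emph{The case $d=6$.} The proposition is now proved for $d=5$. By Subsection \ref{step1}, so is Theorem \ref{thm:count} for $d=5$, and this gives $(*)$ for $d=6$. Take $t_0$ from Lemma \ref{lem:numbers}. Since $x_v=N_v-5m_v+28$, the expected total price of the vertices is $t_0(7N+33n)/5=(\frac75t_0+o(1))N$. Again the observation applies.
\end{proof}

This proves Theorem \ref{thm:count}, and with it Item \ref{it:below} of Theorem \ref{thm:main}.

\subsection{Last step: The second moment for chains}\label{step5}
By monotonicity we may assume that $p^d=\lambda e/(\gamma n)$ for a constant $1<\lambda<\gamma$. Let $K$ be a large integer, depending on $d$ and $\lambda$.

A \emph{stacked disc} is obtained from an ordered $d$-simplex by repeatedly subdividing facets. The first vertex added is the only interior vertex adjacent to all $d+1$ boundary vertices. So, up to isomorphisms that fix the boundary, stacked discs with $k$ interior vertices correspond to $(d+1)$-ary trees with $k$ internal nodes. There are $\frac1{dk+1}\binom{(d+1)k}k=\Theta(\gamma^kk^{-3/2})$ of these.

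Fix a stacked sphere on $2d+2$ vertices with two disjoint ordered facets, the \emph{entrance} and the \emph{exit}, and a third ordered facet $\sigma$. (For example, start with $\partial\{1,\dots,d+2\}$ and let each new vertex subdivide the facet formed by the previous $d+1$ vertices.) A \emph{bead} is obtained by replacing $\sigma$ with a stacked disc with $K-d-1$ interior vertices. A bead has $K+d+1$ vertices, and there are $\beta=\Theta(\gamma^KK^{-3/2})$ beads.

A \emph{chain} is the connected sum of $r=\lfloor(n-d-1)/K\rfloor$ beads, in which the exit of each bead is identified with the entrance of the next. These identified simplices are the \emph{necks}. We fix the last bead, and enlarge its disc by fewer than $K$ vertices so that a chain has exactly $n$ vertices. The facets of the chain that come from the $i$-th bead form the $i$-th \emph{segment}. Every chain triangulates $S^d$ and has $dn-h$ facets. Every vertex lies in one bead or in two consecutive beads, so it has at most $6K$ neighbors.

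Let $T$ count the pairs of a chain and a labeling of its vertices by $[n]$ for which all the facets lie in $X$. Then $\E[T^2]/\E[T]^2=\E\,p^{-|S\cap S'|}$, where $S,S'$ are the facet sets of two independent uniformly random labeled chains. By Chebyshev's inequality it is enough to bound this by $1+o(1)$. We do so for every fixed $S$.

Let $F$ be a set of facets of the unlabeled chain underlying $S'$, covering $v$ vertices. An \emph{embedding} of $F$ is an injection of these vertices into $[n]$ that maps $F$ into $S$. The random labeling extends a given embedding with probability $(n-v)!/n!\le(e/n)^v$. Therefore
\begin{equation}\label{eq:overlap}
\E\,p^{-|S\cap S'|}\le\E\sum_Fp^{-|F|}(e/n)^{v}\cdot\#\{\text{embeddings of }F\}.
\end{equation}

We split $F$ into connected components, where facets that share a vertex are connected. Each component meets an interval of segments. Accordingly, a \emph{pattern} consists of an interval $J\subseteq[r]$, a choice of beads on $J$, a connected set $F$ of facets that meets exactly the segments in $J$, and an embedding of $F$. Call $i\in J$ \emph{full} if $1<i<r$ and the whole $i$-th segment lies in $F$. Let $f$ be the number of full indices, and let $b=|J|-f$. The \emph{weight} of the pattern is
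\[
W=\beta^{-f}p^{-|F|}(e/n)^v=\beta^{-f}(\gamma/\lambda)^v\,p^{\,dv-|F|}.
\]
The components of an embedded set in \eqref{eq:overlap} form a set of patterns that determines it. Their sets of full indices are disjoint, so the random chain agrees with all of them with probability at most $\prod\beta^{-f}$. Hence \eqref{eq:overlap} is at most $\prod(1+W)\le\exp(\sum W)$, taken over all patterns. It remains to show that $\sum W=o(1)$.

\emph{The power of $p$.} We claim that every pattern satisfies
\begin{equation}\label{eq:power}
dv-|F|\ge h+b-2 .
\end{equation}
Consider the $|J|-1$ necks between beads of $J$. If a neck has $u$ vertices in $V(F)$, put $\chi=1$ when $u=d+1$ and $\chi=0$ otherwise. In both cases $du-2\chi\le h$. In each bead of $J$, apply Lemma \ref{lem:sparse} to the facets of $F$ in that bead together with its necks that have $\chi=1$. The inequality is strict for at least $b-2$ beads. Summing over the beads gives
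\[
|F|+2\sum\chi\le d\Big(v+\sum u\Big)-h|J|-(b-2),
\]
and \eqref{eq:power} follows.

\emph{The number of patterns.} Fix $f$ and $b$. There are at most $n2^{f+b}$ choices for $J$ and its full indices. There are at most $C_K^b$ choices for the beads and the facets of $F$ at the other indices.

Delete from the graph of $F$ the interior vertices of the discs of the full segments. The remaining graph is connected, is determined by the choices made so far, and has at most $(2d+2)f+3Kb$ vertices. So it has at most $n(6K)^{(2d+2)f+3Kb}$ embeddings into the graph of $S$.

For each full segment, the image of its disc is now a subset of $S$ with a prescribed boundary modulo $2$. Since $S$ is a sphere, there are at most two such subsets. The image determines both the disc and its embedding. In total there are at most $n^2\big(4(6K)^{2d+2}\big)^fC_K^b$ patterns.

Finally, $v\le Kf+3Kb+d+1$. Together with \eqref{eq:power}, this gives
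\[
\sum W\le Cn^2p^{h-2}\sum_{f\ge0}\left(\frac{4(6K)^{2d+2}\gamma^K}{\beta\lambda^K}\right)^f\ \sum_{b\ge0}(C_Kp)^b .
\]
For large $K$ the ratio of the first series is less than $1/2$, and the ratio of the second tends to $0$. Since $h-2\ge2d+2$ for $d\ge3$, we get $\sum W=O(p^2)=o(1)$. This proves Item \ref{it:above}, and completes the proof of Theorem \ref{thm:main}. \qed

\appendix
\section{Proofs of Technical Claims}

\begin{proof}[Proof of Lemma \ref{lem:sparse}]
The whole sphere gives equality, so let $F$ be a proper subset. We show that $|F|\le d(v-d-1)+1$, which equals $dv-h-1$. This is clear if $F$ is a proper subset of the boundary of a simplex.

We use induction on the number of subdivisions. Suppose that the last one replaced a facet $\sigma$ by the $d+1$ facets at a new vertex $w$. If $F$ contains none of them, the induction hypothesis applies directly. If it contains all of them, replace them by $\sigma$. If it contains between $1$ and $d$ of them, delete them; should nothing remain, we are in the case already treated. Both operations remove at most $d$ facets and at least one vertex, and leave a proper subset of the smaller sphere.
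\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:numbers}]
First let $d\ge6$ and $t_0=0$. Then $\kappa\le\frac12\sum_v\omega(v)^2=\frac12\sum_j1/a_j$. Moving a unit from one part to another that is at least as large decreases $\Pi$.

If $q=3$, then by \eqref{eq:types} at most one part equals $1$. So $\kappa\le1$ and $\Sigma=5$. Also $\Pi\ge6(d-1)$, with equality only for $(d-2,2,1)$. Thus $\Lambda(a,0)<1/d$, except that $\Lambda(a,0)=1/6$ for $d=6$ and $a=(4,2,1)$.

If $q\ge4$, then $\Pi\ge2^{q-1}(d+3-q)$. For $q=4$ we have $\sum1/a_j\le13/4$, so $\Sigma\le53/8$ and
\[
\Lambda(a,0)\le\frac{53}{64(d-1)}<\frac1d .
\]
For $q\ge5$ we have $\Sigma\le1+3q/2$. As $q$ goes from $4$ to $d+1$, each step multiplies the lower bound on $\Pi$ by at least $4/3$ and the upper bound on $\Sigma$ by less than $4/3$. So again $\Lambda(a,0)<1/d$. This proves (a).

For (b), continuity handles all types other than $(4,2,1)$. For that type,
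\[
\Lambda(a,t_0)=\frac{s^{10}(4+\mu)}{30}=\frac16-\frac85t_0+O(t_0^2),
\]
so every sufficiently small $t_0>0$ works.

For (c) we have $s=24/25$ and $\mu=13/12$. If the six weights are listed in decreasing order, then $\kappa=\omega_1\omega_2+\omega_3\omega_4+\omega_5\omega_6$. The types allowed by \eqref{eq:types} are as follows, with the last two columns rounded up.
\[
\begin{array}{l|c|c|c|c}
a&\Pi&\kappa&\Sigma&\Lambda(a,0.04)\\ \hline
(3,2,1)&24&\mu/2+5/18&5.0834&0.14669\\
(2,2,2)&27&3/4&5&0.129\\
(3,1,1,1)&32&\mu^2+\mu/3+1/9&6.896&0.144\\
(2,2,1,1)&36&\mu^2+1/2&6.841&0.127\\
(2,1,1,1,1)&48&2\mu^2+1/4&8.931&0.119\\
(1,1,1,1,1,1)&64&3\mu^2&11.021&0.106
\end{array}
\]
Every entry in the last column is less than $0.1467$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{ABW} E. Ackerman, O. Ben-Zwi and G. Wolfovitz, \emph{Combinatorial model and bounds for target set selection}, Theoret. Comput. Sci. 411 (2010).
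\bibitem{BD1} B. Bagchi and B. Datta, \emph{Lower bound theorem for normal pseudomanifolds}, Expo. Math. 26 (2008).
\bibitem{BD2} B. Bagchi and B. Datta, \emph{On stellated spheres and a tightness criterion for combinatorial manifolds}, European J. Combin. 36 (2014).
\bibitem{Bar} D. Barnette, \emph{A proof of the lower bound conjecture for convex polytopes}, Pacific J. Math. 46 (1973).
\bibitem{Ben} B. Benedetti, \emph{Discrete Morse theory for manifolds with boundary}, Trans. Amer. Math. Soc. 364 (2012).
\bibitem{BZ} B. Benedetti and G. M. Ziegler, \emph{On locally constructible spheres and balls}, Acta Math. 206 (2011).
\bibitem{BDSS} B. A. Burton, B. Datta, N. Singh and J. Spreer, \emph{Separation index of graphs and stacked 2-spheres}, J. Combin. Theory Ser. A 136 (2015).
\bibitem{CP} G. Chapuy and G. Perarnau, \emph{On the number of coloured triangulations of $d$-manifolds}, arXiv:1807.01022.
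\bibitem{DJ} B. Durhuus and T. J\'onsson, \emph{Remarks on the entropy of 3-manifolds}, Nuclear Phys. B 445 (1995).
\bibitem{DP} B. Durhuus and M. Pavelka, \emph{Counting triangulated 3-spheres, nuclei, and polyhedra}, arXiv:2611.16518.
\bibitem{GHL} A. Georgakopoulos, J. Haslegrave and J. Larsson Danielsson, \emph{Random triangulations of the $d$-sphere with minimum volume}, arXiv:2409.00235.
\bibitem{Kalai} G. Kalai, \emph{Rigidity and the lower bound theorem I}, Invent. Math. 88 (1987).
\bibitem{Klee} V. Klee, \emph{A combinatorial analogue of Poincar\'e's duality theorem}, Canad. J. Math. 16 (1964).
\bibitem{LP} E. Lubetzky and Y. Peled, \emph{The threshold for stacked triangulations}, arXiv:2112.12780.
\bibitem{LT} Z. Luria and R. J. Tessler, \emph{A sharp threshold for spanning 2-spheres in random 2-complexes}, Proc. Lond. Math. Soc. 119 (2019); arXiv:1609.09837.
\bibitem{Murai} S. Murai, \emph{Tight combinatorial manifolds and graded Betti numbers}, Collect. Math. 66 (2015).
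\bibitem{PP} O. Parczyk and Y. Person, \emph{Spanning structures and universality in sparse hypergraphs}, Random Structures Algorithms 49 (2016).
\bibitem{Posa} L. P\'osa, \emph{Hamiltonian circuits in random graphs}, Discrete Math. 14 (1976).
\bibitem{Reich} D. Reichman, \emph{New bounds for contagious sets}, Discrete Math. 312 (2012).
\end{thebibliography}

\end{document}
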